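\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\vep}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Rigidity of measures with regular Jacobian]
{Rigidity of measures with regular Jacobian for $C^{1+\alpha}$ maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Inverse SRB measure, folding entropy, measure rigidity, equidistribution of preimages}
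\subjclass[2020]{37C40, 37D25, 37A35}

\begin{abstract}
The known criteria for a measure to be inverse SRB have two hypotheses: the entropy formula of folding type, and regularity of the Jacobian of the measure. We show that, under an irreducibility condition on the derivative, the second implies the first. More precisely, every irreducible ergodic measure of a $C^{1+\alpha}$ map with positive folding entropy and regular Jacobian is absolutely continuous along stable manifolds. The dimension is arbitrary, and degeneracy and zero Lyapunov exponents are allowed. For real-analytic coverings of the two-torus without eigenvalue $\pm1$, irreducibility is not needed. As an application, the preimages of every point equidistribute, in the Ces\`aro sense, for all analytic Anosov coverings of the two-torus and for an open class of non-uniformly hyperbolic conservative maps.
\end{abstract}
\maketitle

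\section{Introduction}

Let $M$ be a closed Riemannian manifold of dimension $\mathsf d$, and let $f:M\to M$ be a $C^{1+\alpha}$ map with degenerate set $\Sigma_f=\{\det Df=0\}$. Let $\mu$ be an invariant probability measure such that
\begin{equation}\label{int}
\int\big|\log|\det D_xf|\big|\,d\mu(x)<\infty .
\end{equation}
To define entropy production for non-invertible systems, Ruelle \cite{Ru96} introduced the folding entropy $F_\mu(f)=H_\mu(\epsilon|f^{-1}\epsilon)$, where $\epsilon$ is the partition into points. The metric entropy is at most $F_\mu(f)$ plus the total rate of contraction \cite{Liu03,LW1}. The case of equality,
\begin{equation}\label{fold}
h_\mu(f)=F_\mu(f)-\int\sum\nolimits_{\lambda_i(x)<0}d_i(x)\lambda_i(x)\,d\mu(x),
\end{equation}
where $d_i$ is the multiplicity of the exponent $\lambda_i$, is the \emph{entropy formula of folding type}. An SRB measure has zero entropy production exactly when it satisfies \eqref{fold}.

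The measure $\mu$ is \emph{inverse SRB} if its conditional measures on stable manifolds are absolutely continuous. Such measures satisfy \eqref{fold}. Conversely, \eqref{fold} and a condition on the Jacobian of $\mu$ together imply that $\mu$ is inverse SRB. Both statements are due to Liu \cite{Liu08} for $C^2$ maps without degeneracy, and to Liao and Wang \cite[Theorem 1.1]{LW} in the present generality. The simplest condition on the Jacobian, Liu's condition (H), is H\"older continuity.

Of the two hypotheses, \eqref{fold} is the one that is hard to check. On a covering map, a fixed point argument produces a measure with any prescribed H\"older Jacobian, but it does not compute the entropy. The aim of this paper is to show that \eqref{fold} need not be assumed.

\begin{Def}\label{def:J}
The measure $\mu$ has \emph{regular Jacobian} if there is a Borel function $J:M\setminus\Sigma_f\to(0,\infty)$ such that
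\begin{itemize}
\item[(i)] $\mu(fB)=\int_BJ\,d\mu$ for every Borel set $B\subset M\setminus\Sigma_f$ on which $f$ is injective;
\item[(ii)] for $\mu$-a.e.\ $x$, the series $\sum_{n\ge0}\big(\log J(f^ny)-\log J(f^nx)\big)$ converges, with bounded sum, for $y$ near $x$ in the local stable manifold of $x$.
\end{itemize}
\end{Def}

By (i), $1/J(y)$ is the conditional probability of $y$ given $fy$, and so $F_\mu(f)=\int\log J\,d\mu$. Item (ii) is a local form of the convergence required in Liu's condition (H)$'$. It holds whenever $\log J$ is H\"older continuous.

Let $\mu$ be ergodic, with distinct exponents $\lambda_1<\lambda_2<\cdots$, of which the first $s$ are negative. The spaces $E_l(x)$ of vectors with exponent at most $\lambda_l$ form the stable flag $0=E_0\subset E_1\subset\dots\subset E_s$. They depend only on $x$. The complementary Oseledets spaces depend also on the choice of a past of $x$.

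\begin{Def}
An ergodic measure $\mu$ is \emph{irreducible} if every measurable $Df$-invariant subbundle $U$ of $TM$ over $(M,\mu)$ satisfies $U\subset E_l$ or $U\supset E_l$ for each $l\le s$.
\end{Def}

For a saddle measure on a surface, this says that the unstable direction does depend on the past. Our main result is the following.

\begin{Thm}\label{thm1}
Let $f$ be a $C^{1+\alpha}$ map of a closed manifold, and let $\mu$ be an ergodic measure satisfying \eqref{int} with $F_\mu(f)>0$. If $\mu$ has regular Jacobian and is irreducible, then $\mu$ is an inverse SRB measure. In particular, the entropy formula of folding type holds.
\end{Thm}

Now let $f$ be a \emph{covering}, by which we mean a local diffeomorphism of degree $d\ge2$. A \emph{weight} is a H\"older function $J>0$ with $\sum_{fy=x}1/J(y)=1$ for all $x$. A \emph{$J$-measure} is a probability measure satisfying Definition \ref{def:J}(i). These are the stationary measures of the Markov chain that moves from $x$ to $y\in f^{-1}x$ with probability $1/J(y)$. They always exist, and they are $f$-invariant. For $J\equiv d$ they are the measures of maximal folding entropy, called fair measures in \cite{MR}. On the two-torus, analyticity removes the irreducibility assumption.

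\begin{Thm}\label{thm2}
Let $f$ be a real-analytic covering of $\T^2$ whose action on homology has no eigenvalue $\pm1$. For every weight $J$, every $J$-measure is an inverse SRB measure.
\end{Thm}

When inverse SRB measures with a given Jacobian are unique, rigidity gives equidistribution from every starting point. Put $J_n=\prod_{k<n}J\circ f^k$. A covering is \emph{Anosov} if it is uniformly hyperbolic on its inverse limit, with non-trivial stable bundle.

\begin{Thm}\label{thm3}
Let $f$ be a covering and $J$ a weight. Assume one of the following.
\begin{itemize}
\item[(a)] $f$ is a real-analytic Anosov covering of $\T^2$.
\item[(b)] $f$ is a transitive $C^{1+\alpha}$ Anosov covering with one-dimensional stable bundle, and at each point the unstable hyperplanes of all the pasts have trivial intersection.
\item[(c)] $f$ is a $C^2$ covering of $\T^2$ that preserves area and is ergodic for it, $J=|\det Df|$, and for some $n$
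\begin{equation}\label{acs}
\sum\nolimits_{f^ny=x}J_n(y)^{-1}\log\|(D_yf^n)^{-1}v\|>0\quad\text{for all $x$ and all unit $v\in T_x\T^2$.}
\end{equation}
\end{itemize}
Then there is exactly one $J$-measure $\mu$. It is inverse SRB, it is the area in case \textup{(c)}, and
\[
\frac1n\sum_{k<n}\ \sum_{f^ky=x}\frac{\varphi(y)}{J_k(y)}\longrightarrow\int\varphi\,d\mu\qquad\text{uniformly in $x\in M$, for every $\varphi\in C(M)$.}
\]
\end{Thm}

Condition \eqref{acs} defines the $C^1$ open class of Andersson, Carrasco and Saghin \cite{ACS}, which contains maps with no dominated splitting. In that class, ergodicity holds when $\pm1$ is not an eigenvalue \cite{An,ACS,LOP}. For Anosov maps, Mihailescu \cite{Mi} obtained the inverse SRB measure from the backward orbits of Lebesgue-typical points. Theorem \ref{thm3} concerns every point.

\begin{Rmk}
Some exception is unavoidable. Section \ref{ex} gives, in every homotopy class of coverings of $\T^2$, a $C^\infty$ map with a fair measure that violates \eqref{fold}. So neither irreducibility in Theorem \ref{thm1} nor analyticity in Theorem \ref{thm2} can be dropped. The eigenvalue condition is needed for the maps $(x,y)\mapsto(2x,g(y))$, where $g$ is a circle diffeomorphism with a sink.
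\end{Rmk}

The closest earlier results concern random diffeomorphisms. Brown and Rodriguez Hertz \cite{BR} proved that a hyperbolic stationary measure of random $C^2$ surface diffeomorphisms is atomic or SRB, unless the stable direction is non-random. Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFR} treated smooth systems in higher dimension. These works build on the exponential drift of Benoist and Quint \cite{BQ} and on the factorization method of Eskin and Mirzakhani \cite{EM}. Theorem \ref{thm1} is the counterpart for the backward chain of a single map, whose inverse branches are only locally defined. From these works, and from Katok and Spatzier \cite{KSp}, we take the idea of producing symmetries of leafwise measures by comparing them at two points of a leaf. We also use the partial entropies of Ledrappier and Young \cite{LY}, and a scale-by-scale count of entropy in the spirit of Hochman and Shmerkin \cite{HS}.

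The new step is an entropy estimate which replaces the drift, and which is the reason that low regularity and zero exponents cause no difficulty. Suppose for simplicity that there is one stable direction. After correction by the Jacobian, the stable leafwise measure at $x$ is determined by $f^mx$ and by the stable derivative of $f^m$. The latter carries only $o(m)$ entropy. If the leafwise measure has no translation symmetry, it essentially determines the position of $x$ on its leaf. The chain rule then shows that the set $f^{-m}(f^mx)$ lies along the unstable direction of almost every past. Irreducibility forbids this.

Section \ref{pes} sets up the Pesin theory and the transverse measures. Section \ref{ent} proves the entropy estimate, and Section \ref{proj} completes the proof of Theorem \ref{thm1}. Theorems \ref{thm2} and \ref{thm3} are proved in Section \ref{app}.

\section{Pesin theory and transverse measures}\label{pes}

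In Sections \ref{pes}--\ref{proj}, $\mu$ is ergodic, satisfies \eqref{int}, has regular Jacobian $J$, and $F:=F_\mu(f)>0$. Irreducibility is used only in Section \ref{proj}. We assume $s\ge1$, since otherwise there is nothing to prove. As $F\le h_\mu(f)$ \cite[Lemma 3.1]{LW}, some exponent is positive. Let $L>1$ be a Lipschitz constant of $f$, and put $\lambda_0=-\infty$.

\subsection{Lyapunov neighborhoods and measurable partitions}
Let $(\hat M,\hat f,\hat\mu)$ be the inverse limit, with points $\hat x=(x_j)_{j\in\Z}$. Write $T_{x_0}M=E_l(x_0)\oplus G_l(\hat x)$, where $G_l$ is the sum of the Oseledets spaces with exponents greater than $\lambda_l$. Partitions of $M$ are viewed as partitions of $\hat M$ through $x_0$. For a partition $Q$ put $Q_j=\hat f^{-j}Q$ and $Q_a^b=Q_a\vee\dots\vee Q_b$. Conditional mutual information is written $I(\cdot\,;\cdot|\cdot)$. Let $\D_t$, $t\ge0$, be nested partitions of $M$ into dyadic cubes of side comparable to $e^{-t}$, taken in finitely many coordinate charts.

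We use four standard facts \cite{BP,LY,QXZ}. For maps with degeneracy under \eqref{int}, see \cite[Section 2]{LW}.

\smallskip
\noindent(P1) For each small $\vep>0$ there are a measurable $r:\hat M\to(0,1)$ with $r\circ\hat f^{\pm1}\ge e^{-\vep}r$, and Lyapunov norms $|v|\le\|v\|_{\hat x}\le|v|/r(\hat x)$, with the following property. Say that $y_j$ is \emph{in the chart} of $\hat x$ if $d(x_j,y_j)\le r(\hat f^j\hat x)^2$. The map $f$ is a diffeomorphism on this ball. Write $v_j=\exp_{x_j}^{-1}y_j=v_j'+v_j''\in E_l\oplus G_l$, where $0\le l\le s$, and use the norm at $\hat f^j\hat x$. If $y_j$ is in the chart, then
\begin{align}
\|v_j''\|\ge\|v_j'\|&\ \Longrightarrow\ \|v_{j+1}''\|\ge\|v_{j+1}'\|\ \text{ and }\ \|v_{j+1}\|\ge e^{\lambda_{l+1}-\vep}\|v_j\|,\label{c1}\\
\|v_{j+1}''\|<\|v_{j+1}'\|&\ \Longrightarrow\ \|v_{j+1}\|\le e^{\lambda_l+\vep}\|v_j\|.\label{c2}
\end{align}

\noindent(P2) For $1\le l\le s$, let $W^l(x)$ be the set of points $y$ whose orbit avoids $\Sigma_f$ and for which $\limsup\frac1n\log d(f^nx,f^ny)\le\lambda_l$. For a.e.\ $x$ this is an immersed, possibly disconnected, manifold tangent to $E_l(x)$. It is the union of the preimages of local manifolds $W^l_\loc(f^nx)$. Their sizes and $C^{1+\alpha}$ bounds vary subexponentially in $n$, and all iterates of $f$ are injective on them. Any negative bound for the $\limsup$ that is less than $\lambda_{l+1}$ gives the same set. Let $W^0(x)$ be the countable set of such $y$ with $f^ny=f^nx$ for some $n$.

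\smallskip
\noindent(P3) There is a measurable partition $\xi$ of $M$ with $\xi_1\preceq\xi_0$ such that $\xi_{-n}$ increases to the partition of $\hat M$ into points. For a.e.\ $x$, the atom $\xi(x)$ contains a neighborhood of $x$ in $W^s_\loc(x)$, and lies in $f^{-n}W^s_\loc(f^nx)$ for some $n$ \cite[Lemmas 2.5 and 4.1]{LW}. The partitions $\xi^l(x)=\xi(x)\cap W^l(x)$ are measurable and have the same properties with respect to $W^l$.

\smallskip
\noindent(P4) Fix $\vep$ and a set $\Lambda=\{r\ge r_0\}$ of positive measure. There is a countable partition $Q$ of $\hat M$, of finite entropy, with the following property. If $\hat y\in Q_a^b(\hat x)$, then $d(x_j,y_j)\le\frac12r(\hat f^j\hat x)^2$ from the first time $j\ge a$ with $\hat f^j\hat x\in\Lambda$ until time $b$. To obtain $Q$, apply Ma\~n\'e's lemma \cite{Ma} to the radius $\frac12r_0^2(e^{2\vep}L)^{-n(\hat x)}$ on $\Lambda$, where $n(\hat x)$ is the return time. We call $Q$, and each refinement of finite entropy, \emph{$\vep$-adapted}.

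\subsection{Linear coordinates}
Fix $1\le i\le s$. Put $\bar E=E_i/E_{i-1}$. Let $a(x):\bar E(x)\to\bar E(fx)$ be the cocycle induced by $Df$, and let $a_n(x)$ be its iterates. Its only exponent is $\lambda_i$. Let $D^l$ be the Jacobian of $f$ along $W^l$, with $D^0=1$. The next lemma is the first-order part of the non-stationary normal form; compare \cite{KK,KS}.

\begin{Lem}\label{lem:Pi}
For $x$ in a set of full measure there is a $C^1$ submersion $\Pi_x:W^i(x)\to\bar E(x)$, with $\Pi_x(x)=0$ and with derivative at $x$ equal to the quotient map, such that:
\begin{itemize}
\item[(i)] $\Pi_{fx}\circ f=a(x)\Pi_x$;
\item[(ii)] $\Pi_x(z)=\Pi_x(z')$ if and only if $\limsup\frac1n\log d(f^nz,f^nz')\le\lambda_{i-1}$;
\item[(iii)] if $y\in W^i(x)$ also belongs to this set, then $\Pi_x=\tau_{xy}\circ\Pi_y$ for an affine isomorphism $\tau_{xy}$;
\item[(iv)] the normal Jacobian of $\Pi_x$ at $z$ is $\prod_{n\ge0}\bar D(f^nz)/\bar D(f^nx)$, where $\bar D=D^i/D^{i-1}$.
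\end{itemize}
\end{Lem}

\begin{proof}
Write $W^i_\loc(f^nx)$ as a graph over $E_i(f^nx)$. Then $f$ becomes a sequence of maps $g_n$ fixing $0$, with $Dg_n(0)=Df|_{E_i}$. Put $g^n=g_{n-1}\circ\dots\circ g_0$. For small $\vep$,
\[
\|Dg^n\|\le Ce^{n(\lambda_i+\vep)},\qquad \|a_n^{-1}\|\le Ce^{n(\vep-\lambda_i)},
\]
and the $\alpha$-H\"older constant of $Dg_n$ is at most $Ce^{n\vep}$. Let $\mathrm{pr}:E_i\to\bar E$ be the quotient map. Consecutive terms of the sequence $a_n^{-1}\,\mathrm{pr}\,g^n$ differ in $C^1$ by at most $Ce^{n(\alpha\lambda_i+4\vep)}$, and their $C^{1+\alpha}$ norms grow at most exponentially. By interpolation they converge to a map $\Pi_x$ of class $C^{1+\beta}$, for some $\beta>0$. The bounds for $\Pi_{f^nx}$ vary subexponentially in $n$. Property (i) holds by construction, and we use it to extend $\Pi_x$ to $W^i(x)$.

If the orbits of $z$ and $z'$ approach at a rate faster than $\lambda_i$, then (i) gives $\Pi_x(z)=\Pi_x(z')$. Conversely, suppose that the two values agree. The chord from $f^nz$ to $f^nz'$ then makes an exponentially small angle with $E_{i-1}(f^nx)$, so it is contracted at rate at most $\lambda_{i-1}$. If $i=1$, it vanishes for large $n$. This proves (ii).

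By (ii), $\Pi_{f^nx}=\tau_n\circ\Pi_{f^ny}$ near $f^ny$ for large $n$, where $\tau_n$ is $C^{1+\beta}$ with subexponential bounds. By (i), $\Pi_x=a_n(x)^{-1}\tau_n\,a_n(y)\circ\Pi_y$. On a bounded set, the derivative of $a_n(x)^{-1}\tau_n\,a_n(y)$ oscillates by at most $e^{n\beta\lambda_i+o(n)}$. This gives (iii). Finally, (iv) follows from (i), because the normal Jacobian of $\Pi_{f^nx}$ at $f^nz$ tends to $1$.
\end{proof}

\subsection{Transverse measures and their symmetries}
Let $\vol^l$ be the Riemannian volume on $W^l(x)$, with $\vol^0$ the counting measure. Define
\[
d\omega^l_x(z)=\prod_{n\ge0}\frac{J(f^nx)\,D^l(f^nz)}{J(f^nz)\,D^l(f^nx)}\ d\vol^l(z).
\]
The product converges by (P2) and Definition \ref{def:J}(ii); compare \cite[Lemma 3.2]{LW}. If $f$ is injective on $B$, then $f_*(J\omega_x^l|_B)=c(x)\,\omega^l_{fx}|_{fB}$, with $c(x)$ independent of $B$. We shall prove the following statement by induction on $l$.

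\smallskip
\noindent(AC$_l$) For a.e.\ $x$, the conditional measure of $\mu$ on $\xi^l(x)$ is proportional to $\omega^l_x|_{\xi^l(x)}$.
\smallskip

Statement (AC$_0$) follows from Definition \ref{def:J}(i), and (AC$_s$) says that $\mu$ is inverse SRB. \emph{Until the end of Section \ref{proj} we assume \textup{(AC$_l$)} for all $l<i$.}

By the coarea formula, $\omega^i_x=\int_{\bar E(x)}\omega_{x,w}\,dw$, where $\omega_{x,w}$ is carried by $\Pi_x^{-1}(w)$. By Lemma \ref{lem:Pi}(ii) and (iv), $\omega_{x,\Pi_x(y)}$ is proportional to $\omega^{i-1}_y$.

\begin{Lem}\label{lem:nu}
There is a measurable family of Radon measures $\nu_x$ on $\bar E(x)$, defined up to constant factors and containing $0$ in their supports, such that on a set of full measure:
\begin{itemize}
\item[(i)] the conditional measure on $\xi^i(x)$ is proportional to $\int\omega_{x,w}|_{\xi^i(x)}\,d\nu_x(w)$;
\item[(ii)] $\nu_{fx}\propto a(x)_*\nu_x$;
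\item[(iii)] $\nu_x\propto(\tau_{xy})_*\nu_y$ whenever $y\in\xi^i(x)$.
\end{itemize}
\end{Lem}

\begin{proof}
Disintegrate the conditional measure $\mu^i_x$ on $\xi^i(x)$ over $\Pi_x$. The fibers are atoms of $\xi^{i-1}$. By (AC$_{i-1}$), the formula in (i) holds for a unique measure $\nu^0_x$ on the set $\Omega_x=\{w:\omega_{x,w}(\xi^i(x))>0\}$. This set is a neighborhood of $0$, and $\nu^0_x$ is finite near $0$.

By Definition \ref{def:J}(i), $f_*(J\mu^i_x|_B)=c'(x)\mu^i_{fx}|_{fB}$ for all $B\subset\xi^i(x)$ on which $f$ is injective. The measures $\omega_{x,w}$ transform in the same way, with a constant independent of $w$. Hence $\nu^0_{fx}$ is proportional to $a(x)_*\nu_x^0$ on $a(x)\Omega_x$.

After normalization, the measures $(a_n(x)^{-1})_*\nu^0_{f^nx}$ therefore extend one another. By recurrence their domains exhaust $\bar E(x)$, and each bounded set eventually has finite mass. Let $\nu_x$ be the common extension. It satisfies (i) and (ii). If $y\in\xi^i(x)$, then $f^nx$ and $f^ny$ have the same conditional measure for every $n\ge0$. Thus (iii) holds on each of these domains.
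\end{proof}

Let $S_x$ be the group of affine automorphisms $\tau$ of $\bar E(x)$ with $\tau_*\nu_x\propto\nu_x$. It is closed, hence a Lie group.

\begin{Lem}\label{lem:V}
There is an invariant measurable subbundle $\bar V\subset\bar E$ such that, for a.e.\ $x$, the measure $\nu_x$ is invariant under translations by $\bar V(x)$, and each component of $S_x$ sends $0$ into a single coset of $\bar V(x)$.
\end{Lem}

\begin{proof}
The Lie algebras $\mathfrak s_x$ of the groups $S_x$ form a subbundle of $\mathfrak{gl}(\bar E)\oplus\bar E$, invariant under the cocycle $\operatorname{Ad}(a)\oplus a$. The two summands have the single exponents $0$ and $\lambda_i\ne0$. The Oseledets theorem on $\hat M$ gives $\mathfrak s_x=(\mathfrak s_x\cap\mathfrak{gl})\oplus\bar V(x)$, where $\bar V(x)$ consists of the translations in $\mathfrak s_x$. So the orbit of $0$ under the identity component is $\bar V(x)$. Since $\bar V(x)$ is normal in $S_x$, the assertion about components follows.

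Translation by $v\in\bar V(x)$ multiplies $\nu_x$ by $e^{c_x(v)}$, where $c_x$ is a linear form and $c_{fx}\circ a(x)=c_x$. If $c_x\neq0$, then $\|c_{f^nx}\|\to\infty$. By recurrence, $c_x=0$ a.e.
\end{proof}

If $\bar V=\bar E$, then $\nu_x$ is Lebesgue measure and (AC$_i$) holds. In general, let $V\subset E_i$ be the preimage of $\bar V$, and define
\[
\eta(x)=\{y\in\xi^i(x):\Pi_x(y)\in\bar V(x)\}.
\]
By Lemma \ref{lem:nu}, $\eta$ is a measurable partition with $\eta_1\preceq\eta_0$. Near a typical point $x$, the atom $\eta(x)$ is a $C^1$ disc tangent to $V(x)$. The conditional measures on the atoms are absolutely continuous. Consequently
\begin{equation}\label{dimV}
H(\D_T|\eta_0)=T\dim V+o(T).
\end{equation}
If $y\in\eta(x)$, then the translation part of $\tau_{xy}$ preserves $\nu_x$, so $\nu_x$ is a linear image of $\nu_y$. Fix measurable orthonormal frames, so that $\bar E(x)=\R^q$, and choose measurably a point in each atom of $\eta$. We obtain
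\begin{equation}\label{b}
\nu_x\propto b(x)_*\nu^*_x,\qquad b(x)\in GL_q(\R),\qquad\nu^*\text{ is constant on the atoms of }\eta.
\end{equation}

\subsection{Partial entropies}
Put $d_l'=d_l$ for $l<i$, and $d_i'=\dim\bar V$. Define
\[
h_{\xi^l}=F+\sum\nolimits_{j\le l}d_j'|\lambda_j|\quad(l<i),\qquad h_\eta=F+\sum\nolimits_{j\le i}d_j'|\lambda_j|.
\]

\begin{Lem}\label{lem:partial}
Let $\zeta$ be $\eta$, or $\xi^l$ with $l<i$. Then $H(\zeta_0|\zeta_1)=h_\zeta$, and there is a partition $Q^\zeta$ of $M$, of finite entropy, with $\zeta_0\preceq\zeta_1\vee Q^\zeta$. For every partition $Q$ of $\hat M$ of finite entropy and every fixed $n\ge0$,
\begin{equation}\label{upper}
H(Q_{-k}^{-1}|\zeta_n)\le kh_\zeta+o(k).
\end{equation}
\end{Lem}

\begin{proof}
The first assertion is the computation of \cite[Section 3]{LW}. Let $\psi$ be the conditional density on the atoms of $\zeta$, and let $D$ be the Jacobian of $f$ along them. The conditional measure on $\zeta_1(x)$ has density $\psi(fz)D(z)/J(z)$. So it gives $\zeta_0(x)$ the mass $\psi(fx)D(x)/(\psi(x)J(x))$. This mass is at most $1$, so $\log\psi\circ f-\log\psi$ is bounded above by an integrable function. Its integral is then zero \cite[Proposition 2.2]{LS}. Hence $H(\zeta_0|\zeta_1)=\int(\log J-\log D)\,d\mu=h_\zeta$.

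Number the atoms of $\zeta_0$ inside each atom of $\zeta_1$ in order of decreasing conditional mass. The $n$-th atom has mass at most $1/n$, so the logarithm of this number is integrable. The partition $Q^\zeta$ according to this number has finite entropy.

Finally, $H(Q_{-k}^{-1}|\zeta_n)\le H(\zeta_{-k}|\zeta_n)+\sum_{j<k}H(Q|\zeta_{-j})$. The first term equals $(k+n)h_\zeta$, and $H(Q|\zeta_{-j})\to0$ by (P3).
\end{proof}

\section{Proof of Theorem \ref{thm1} -- the entropy estimate}\label{ent}

This section shows that a point $x_0$, once it is located in a small cube and its image $x_m$ is located on an atom of $\eta$, has a past that is almost independent of its own atom $\eta(x_0)$.

\begin{Prop}\label{key}
Fix $\chi$ with $\lambda_i<\chi<\min(\lambda_{i+1},0)$. There is $C_1>0$ such that for each small $\vep>0$ there is an $\vep$-adapted partition $Q$ with the following property. For every $C_0$, all sufficiently large $T$, and all $0\le m\le C_0T$,
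\[
I\big(Q_{-N}^0\,;\,\eta_0\,\big|\,\eta_m\vee\D_T\big)\le C_1\vep T,\qquad\text{where }N=\lfloor T/|\chi|\rfloor.
\]
\end{Prop}

A \emph{coupling} is a probability measure on $\hat M\times\hat M$ with both marginals equal to $\hat\mu$. By Lusin's theorem, weak convergence of couplings implies convergence of the integral of $\Phi(u(\hat x),u'(\hat y))$ whenever $\Phi$ is bounded and continuous and $u,u'$ are measurable. For a $\sigma$-algebra $\mathcal I$, let $\rho_{\mathcal I}$ be the law of two points chosen conditionally independently given $\mathcal I$.

Let $\zeta$ be as in Lemma \ref{lem:partial}. A measurable set $\mathscr R\subset\hat M\times\hat M$ is \emph{$\zeta$-bounded} if for each $\delta>0$ there are integers $n,p$ and a set $Y$ with $\hat\mu(Y)>1-\delta$ such that, for every $\hat x\in Y$, the set $\{\hat y\in Y:(\hat x,\hat y)\in\mathscr R\}$ meets at most $p$ atoms of $\zeta_n$.

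\begin{Lem}\label{lem:limit}
Let $\mathscr R$ be $\zeta$-bounded, let $Q$ have finite entropy, and let $\vep>0$. The following holds for all sufficiently large $k$. If $\mathcal I_n$ is a sequence of $\sigma$-algebras such that every limit point of $\rho_{\mathcal I_n}$ is carried by $\mathscr R$, then
\[
\limsup\nolimits_{n\to\infty}H(Q_{-k}^{-1}|\mathcal I_n)<k(h_\zeta+\vep).
\]
\end{Lem}

\begin{proof}
For a coupling $\rho$, let $\Psi(\rho)$ be the entropy of $Q_{-k}^{-1}(\hat y)$ conditioned on $\hat x$. Then $H(Q_{-k}^{-1}|\mathcal I)=\Psi(\rho_{\mathcal I})$. The function $\Psi$ is upper semicontinuous, since it is the infimum, over finite partitions of the first factor, of continuous functions. It therefore suffices to bound $\Psi(\rho)$ uniformly over the couplings carried by $\mathscr R$.

On the event $\{\hat x,\hat y\in Y\}$, the point $\hat x$ determines $\zeta_n(\hat y)$ up to $p$ choices. The complementary event has probability at most $2\delta$. It contributes at most $k\,\theta(\delta)$, where
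\[
\theta(\delta)=\sup_{\hat\mu(B)\le2\delta}\int_B-\log\hat\mu(Q(\hat y))\,d\hat\mu(\hat y)\longrightarrow0\quad\text{as }\delta\to0 .
\]
Thus $\Psi(\rho)\le\log2p+H(Q_{-k}^{-1}|\zeta_n)+k\,\theta(\delta)$. Choose $\delta$ with $\theta(\delta)<\vep/2$, and apply \eqref{upper}.
\end{proof}

Fix a small $\vep$ and an $\vep$-adapted partition $Q$ that refines $Q^\eta$. Let $t(\hat x)\ge0$ be the time of the first visit to $\Lambda$. For $0\le l\le i$ put
\begin{gather*}
\mathscr R_l=\big\{(\hat x,\hat y):d(x_j,y_j)\le e^{(\lambda_l+\vep)(j-t(\hat x))}\text{ for all }j>t(\hat x)\big\},\\
\mathscr R=\big\{(\hat x,\hat y)\in\mathscr R_i:\nu_{y_0}\propto B_*\nu_{x_0}\text{ for some $B\in GL_q(\R)$ with }\|B^{\pm1}\|\le e^2\big\}.
\end{gather*}

\begin{Lem}\label{lem:R}
\textup{(i)} $\mathscr R_l$ is $\xi^l$-bounded for $l<i$, and $\mathscr R$ is $\eta$-bounded.

\textup{(ii)} Let $l\le i$ and $n\to\infty$. Suppose that the couplings $\rho_n$ are carried by pairs with
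\[\hat y\in Q_0^n(\hat x),\qquad d(x_n,y_n)\le Ce^{n(\lambda_{l+1}-3\vep)}.\]
Then every limit point of $\rho_n$ is carried by $\mathscr R_l$.
\end{Lem}

\begin{proof}
(i) For a.e.\ $\hat x$ and all large $n$, every pair $(\hat x,\hat y)\in\mathscr R_l$ satisfies $y_n\in W^l_\loc(x_n)$, by (P1) and (P2). The distance from $y_n$ to $x_n$ tends to $0$ uniformly in $\hat y$. By recurrence there is $n=n(\hat x)$ such that all these points $y_n$ lie in a small compact disc contained in $\xi^l(x_n)$. This proves the assertion for $l<i$, with $p=1$.

Now let $(\hat x,\hat y)\in\mathscr R$ be a pair of typical points, and take $n=n(\hat x)$ as above with $l=i$. By Lemma \ref{lem:nu},
\[
\tau_{x_ny_n}\circ a_n(y_0)\,B\,a_n(x_0)^{-1}\in S_{x_n}.
\]
This map sends $0$ to $\Pi_{x_n}(y_n)$. The maps $\tau_{x_ny_n}$ range over a compact set, because they are given by the value and the derivative of $\Pi_{x_n}$ on a compact disc. Restrict to a set $Y$ of large measure on which $n(\cdot)\le n_0$ and $\|a_j^{\pm1}\|$ is bounded for $j\le n_0$. The displayed map then lies in a compact subset of $S_{x_n}$, which meets finitely many components. By Lemma \ref{lem:V}, $y_n$ lies in one of finitely many atoms of $\eta$. After shrinking $Y$, the number of these atoms is bounded. Since $\eta_{n_0}\preceq\eta_n$, the assertion follows.

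(ii) Write $t=t(\hat x)$. The points $y_j$ are in the charts for $t\le j\le n$. By \eqref{c1} and \eqref{c2}, for $t<j\le n$,
\[
\|v_j\|\le\max\big\{e^{(\lambda_l+\vep)(j-t)},\ e^{-(\lambda_{l+1}-\vep)(n-j)}\|v_n\|\big\}.
\]
Since $\|v_n\|\le Ce^{n(\lambda_{l+1}-2\vep)}/r(\hat x)$, the second term is at most $C(\hat x,j)e^{-\vep n}$. Let $n\to\infty$ with $j$ fixed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Take $\vep$ so small that $\chi<\lambda_{i+1}-3\vep$. Let $k$ be large, and let $j$ range over the multiples of $k$.

\emph{Step 1: recording the derivative.} On $GL_q(\R)$ use the right-invariant pseudometric
\[\dist(g,g')=\log\max(\|gg'^{-1}\|,\|g'g^{-1}\|).\]
Partition the group into the Voronoi cells of a maximal $1$-separated set. The cells have diameter at most $2$, and a ball of radius $R$ meets at most $e^{C(R+1)}$ of them. Hence the cell of a random matrix whose mean distance from a given point is $R$ has entropy at most $C(R+1)$. By the $L^1$ subadditive ergodic theorem,
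\begin{equation}\label{sub}
\int\dist\big(a_n^{-1},e^{-n\lambda_i}\mathrm{Id}\big)\,d\mu=o(n).
\end{equation}

Put $\beta_j=a_{m+j}(x_{-j})^{-1}b(x_m)$. By Lemma \ref{lem:nu}(ii) and \eqref{b},
\begin{equation}\label{beta}
\nu_{x_{-j}}\propto(\beta_j)_*\nu^*_{x_m}.
\end{equation}
Let $\mathcal C_j$ be the partition according to the cell of $\beta_j$, except that the set $\{\dist(b(x_m),\mathrm{Id})>\sqrt T\}$ is made into a single atom. The measure of this exceptional atom tends to $0$ as $T\to\infty$. We have $\beta_{j+k}=a_k(x_{-j-k})^{-1}\beta_j$. So for large $k$, \eqref{sub} gives
\begin{equation}\label{cells}
H(\mathcal C_0)=o(T),\qquad H(\mathcal C_{j+k}|\mathcal C_j)\le\vep k .
\end{equation}

\emph{Step 2: one block.} Put
\[
\mathcal I_j=\eta_m\vee\D_T\vee Q_{-j}^0\vee\mathcal C_0\vee\mathcal C_k\vee\dots\vee\mathcal C_j,\qquad T_l=\frac{T}{|\lambda_l|+3\vep}\quad(1\le l\le i).
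\]
We claim that for large $T$ and $\sqrt T\le j\le N$,
\begin{equation}\label{block}
H(Q_{-j-k}^{-j-1}|\mathcal I_j)\le k\Big(F+\sum\nolimits_{l\le i:\ T_l<j}d_l'|\lambda_l|+\vep\Big).
\end{equation}
Otherwise \eqref{block} fails along a sequence of triples $(T,m,j)$ with $T\to\infty$. Shift time by $j$, so that time $-j$ becomes time $0$. Two points in the same atom of the shifted $\sigma$-algebra have the same $Q_0^j$-name, and satisfy $d(x_j,y_j)\le Ce^{-T}$.

Suppose first that, along a subsequence, $j\le T_{l+1}$ for some $l<i$, and take $l$ minimal. Then $e^{-T}\le e^{j(\lambda_{l+1}-3\vep)}$. By Lemma \ref{lem:R}(ii), the limit couplings are carried by $\mathscr R_l$. Lemma \ref{lem:limit} with $\zeta=\xi^l$ gives \eqref{block}, a contradiction.

Suppose next that $j>T_i$. Since $j\le N$, we have $e^{-T}\le e^{j\chi}$, so the limit couplings are carried by $\mathscr R_i$. Outside the exceptional atom, \eqref{beta} shows that $\nu_{y_0}\propto B_*\nu_{x_0}$ with $\|B^{\pm1}\|\le e^2$. Normalize the measures $\nu_x$ by a fixed compactly supported function that is positive at $0$. The last relation is then closed in the vague topology, so it passes to the limit. The limit couplings are thus carried by $\mathscr R$. Lemma \ref{lem:limit} with $\zeta=\eta$ again gives a contradiction. The sets $\mathscr R_l$ and $\mathscr R$ do not depend on $k$, so one choice of $k$ serves in all cases.

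\emph{Step 3: the chain rule.} The blocks with $j<\sqrt T$ contribute $o(T)$. Summing \eqref{cells} and \eqref{block}, and using $N\ge T_i$ and $\sum d_l'=\dim V$, we obtain
\begin{align*}
H(Q_{-N}^0|\eta_m\vee\D_T)&\le NF+\sum\nolimits_{l\le i}d_l'|\lambda_l|(N-T_l)+2\vep N+o(T)\\
&\le Nh_\eta-T\dim V+C\vep T,
\end{align*}
where $C$ depends only on $\chi$ and the Lyapunov spectrum. On the other hand, $Q$ refines $Q^\eta$, so $H(Q_{-N}^0|\eta_0)\ge H(\eta_{-N}|\eta_0)=Nh_\eta$. By \eqref{dimV},
\[
H(Q_{-N}^0|\eta_0\vee\D_T)\ge Nh_\eta-T\dim V-o(T).
\]
Since $\eta_m\preceq\eta_0$, the mutual information in the proposition is the difference of these two conditional entropies.
\end{proof}

\section{Proof of Theorem \ref{thm1} -- projections}\label{proj}

We estimate in two ways the entropy of $x_0$ at exponentially small scales, given $\eta(x_m)$. Put $K=1+\log L$. The first estimate says that folding spreads the point transversally to $V$.

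\begin{Lem}\label{lem:lower}
$H(\D_{Km}|\eta_m)\ge Km\dim V+mF-o(m)$.
\end{Lem}

\begin{proof}
Since $\eta_m\preceq\eta_0$,
\[
H(\D_{Km}|\eta_m)=H(\D_{Km}|\eta_0)+H(\eta_0|\eta_m)-H(\eta_0|\eta_m\vee\D_{Km}).
\]
The first term is given by \eqref{dimV}, and the second is $mh_\eta\ge mF$. The third is at most $\sum_{j<m}H(Q^\eta_j|\D_{Km})$. For $j<m$, the image under $f^j$ of a cube of $\D_{Km}$ has diameter $O(e^{-m})$. As $Q^\eta$ is a partition of $M$ of finite entropy, Lusin's theorem shows that the summands tend to $0$ uniformly in $j$.
\end{proof}

Fix $\chi$ as in Proposition \ref{key}, and fix $\kappa>1$ with $\kappa|\chi|<|\lambda_i|$. In the rest of this section, $C$ depends only on $f$, $\mu$, $\chi$ and $\kappa$.

\begin{Lem}\label{lem:window}
Suppose that $\mu$ is irreducible and $\bar V\ne\bar E$. For every $\delta>0$, all large $m$, and $\delta m\le T\le Km$,
\[
H(\D_{\kappa T}|\eta_m\vee\D_T)\le(\kappa-1)T\dim V+C\delta T .
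\]
\end{Lem}

\begin{proof}
\emph{Step 1: independent pasts.} Write $G=G_i$. Let $U(x)$ be the space of vectors that lie in $V(x)+G(\hat x)$ for almost every past $\hat x$ of $x$. The pasts of $fx$ that pass through $x$ have positive probability, so $U(fx)\subset D_xf\,U(x)$. The dimension of $U$ is constant by recurrence and ergodicity. Hence $U$ is an invariant subbundle.

We have $U\cap E_i=V\ne E_i$. Irreducibility gives $U\subset E_i$, that is, $U=V$. So a subspace strictly containing $V(x)$ fails to lie in $V(x)+G(\hat x)$ with positive probability. We may therefore choose $p$ such that, for $p$ independent pasts $\hat x^1,\dots,\hat x^p$ of a $\mu$-random point $x$,
\begin{equation}\label{inter}
\bigcap\nolimits_{n\le p}\big(V(x)+G(\hat x^n)\big)=V(x)\qquad\text{with probability greater than }1-\delta.
\end{equation}
We may assume that $\delta$ is small. Put $\vep=\delta/p$, and take $Q$ and $N$ from Proposition \ref{key}.

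\emph{Step 2: slabs.} Let $k$ be large; it is fixed before $m$. Working in the coordinate charts, let $\mathsf V$ and $\mathsf G$ be finite-valued $e^{-k}$-approximations of $V(x_0)$ and $G(\hat x)$. Let $t$ range over the numbers in $T+k\mathbb N$ with $t+k\le\kappa T$, and put
\[\F_t=\eta_m\vee\mathsf V\vee\mathsf G\vee\D_t.\]
For a subspace $P$, let $\pi^P$ divide each cube of $\D_t$ into slabs parallel to $P$, by means of a grid of side $e^{-t-k}$ in $P^\perp$. Write $\mathcal P\lhd\mathcal P'$ if $H(\mathcal P|\mathcal P'\vee\F_t)\le C\vep k$.

Each slab partition, and also $\D_{t+k}$, has $O(e^{\mathsf dk})$ atoms in a cube of $\D_t$. To prove $\mathcal P\lhd\mathcal P'$ for large $k$, it therefore suffices to find a set of measure $1-\vep$ on which each atom of $\mathcal P'\vee\F_t$ meets a number of atoms of $\mathcal P$ that is bounded independently of $k$. We claim that, for large $T$:
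\begin{itemize}
\item[(a)] $\pi^{\mathsf G}\lhd\D_{t+k}$, \ $\pi^{\mathsf V+\mathsf G}\lhd\pi^{\mathsf G}$, \ $\pi^{\mathsf V+\mathsf G}\lhd\pi^{\mathsf V}$, \ and \ $\D_{t+k}\lhd\pi^{\mathsf V}\vee\pi^{\mathsf G}$;
\item[(b)] $\pi^{\mathsf V}\lhd\eta_0$;
\item[(c)] $\pi^{\mathsf G}\lhd Q_{-N}^0$.
\end{itemize}
Item (a) is linear algebra on a set where the angle between $V$ and $G$ is bounded below. Item (b) follows from Egorov's theorem, since near $x$ the atom $\eta(x)$ is a $C^1$ disc tangent to $V(x)$.

For (c), let $\hat y$ and $\hat x$ lie in the same atom of $Q_{-N}^0\vee\D_t$. For $\hat x$ outside a set of small measure, $y_j$ is in the chart for $-N+O(1)\le j\le0$. Suppose that $y_0-x_0$ is at distance more than $e^{-t-k}$ from $G(\hat x)$. This vector has length $O(e^{-t})$, so its angle with $G(\hat x)$ is bounded below in terms of $k$. For large $T$, the dynamics is nearly linear during any fixed number of backward steps. Hence $\|v_j''\|<\|v_j'\|$, for the splitting $E_i\oplus G$, after a number of backward steps that does not depend on $T$. By \eqref{c1} and \eqref{c2}, the norm then grows by a factor at least $e^{|\lambda_i|-\vep}$ at each further backward step. Since the orbit stays in the charts, $e^{-\kappa T}e^{N(|\lambda_i|-\vep)}$ must be bounded. This is false for large $T$, because $\kappa|\chi|<|\lambda_i|-\vep$. This proves (c).

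\emph{Step 3: the projection along $V+G$ has little entropy.} Put
\[
u_t=H(\pi^{\mathsf V+\mathsf G}|\F_t),\qquad c_t=H(\D_{t+k}|\eta_0\vee\F_t).
\]
Using first (c) and (a), then (a), and then (a) and (b), we obtain
\begin{align*}
I(Q_{-N}^0;\D_{t+k}|\F_t)&\ge H(\pi^{\mathsf G}|\F_t)-C\vep k\\
&\ge u_t+H(\pi^{\mathsf G}|\pi^{\mathsf V}\vee\F_t)-C\vep k\ \ge\ u_t+c_t-C\vep k .
\end{align*}
Sum over $t$, and let $T'$ be the last value of $t+k$. The left side telescopes to $I(Q_{-N}^0;\D_{T'}|\F_T)$, and
\[
I(Q_{-N}^0;\D_{T'}|\F_T)\le I(Q_{-N}^0;\eta_0|\F_T)+H(\D_{T'}|\eta_0\vee\F_T).
\]
The last term equals $\sum_tc_t$. The entropy of $\mathsf V\vee\mathsf G$ is bounded independently of $T$. Proposition \ref{key} therefore gives
\begin{equation}\label{ut}
\sum\nolimits_tu_t\le C\vep T .
\end{equation}

\emph{Step 4: combining $p$ projections.} Enlarge the probability space by $p$ independent pasts of $x_0$. Let $\mathsf G^1,\dots,\mathsf G^p$ be the corresponding approximations, and put $\F^*_t=\eta_m\vee\mathsf V\vee\bigvee_n\mathsf G^n\vee\D_t$. By \eqref{inter}, outside an event of probability $2\delta$ the partitions $\pi^{\mathsf V+\mathsf G^n}$ together determine $\pi^{\mathsf V}$, up to a number of choices bounded independently of $k$. Each atom of $\pi^{\mathsf V}$ meets $O(e^{k\dim V})$ cubes of $\D_{t+k}$. Hence, for large $k$,
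\[
H(\D_{t+k}|\F_t^*)\le k\dim V+p\,u_t+C\delta k .
\]
The sum of the left side over $t$ is $H(\D_{\kappa T}|\eta_m\vee\D_T)+O(1)$. Now use \eqref{ut} and $p\vep=\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Suppose that $\bar V\ne\bar E$. Apply Lemma \ref{lem:window} with $T=\kappa^{-n}Km$, for all $n\ge1$ such that $T\ge\delta m$. The remaining coarse scales have entropy at most $C\delta m$. Summing, we get
\[
H(\D_{Km}|\eta_m)\le Km\dim V+C\delta m
\]
for large $m$. If $C\delta<F$, this contradicts Lemma \ref{lem:lower}. Hence $\bar V=\bar E$, and (AC$_i$) holds. By induction (AC$_s$) holds, so $\mu$ is inverse SRB. Formula \eqref{fold} follows from \cite[Theorem 1.1]{LW}.
\end{proof}

\section{Applications}\label{app}

Let $f$ be a covering and $J$ a weight. Invariant sets are unions of fibers of $f$, so the ergodic components of a $J$-measure are $J$-measures. Since $\min J>1$, they have positive folding entropy.

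\subsection{Analytic coverings of the torus}
We prove Theorem \ref{thm2}. Let $\tilde f$ be a lift of $f$, with linear part $A$, and let $L$ be a Lipschitz constant for $\tilde f^{\pm1}$. Suppose, for a contradiction, that an ergodic $J$-measure $\mu$ is not inverse SRB. Then $\lambda_1<0<\lambda_2$ and $\bar V=0$.

Refine $\xi$ by $\bigvee_{n\ge0}f^{-n}P$, where $P$ is a finite partition into small rectangles whose boundaries have neighborhoods of polynomially small measure. Property (P3) is preserved. Now $\eta=\xi^0$ is the partition into points, and Proposition \ref{key} has the following consequence.

\begin{Lem}\label{lem:pairs}
There are $c,C>0$ with the following property. For each small $\delta>0$ and each $R>1$ there is $\varrho>0$ such that, for all large $m$, one can couple two $\mu$-random points $x,x'$, each with two independent pasts, so that with probability at least $1-C\delta$:
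\begin{itemize}
\item[(i)] $x'\ne x$, $f^mx'=f^mx$, and $d(x,x')\le Ce^{-\delta m}$;
\item[(ii)] for the first pasts, and also for the second, the unstable manifolds contain arcs $\gamma\ni x$ and $\gamma'\ni x'$ that are graphs over the same segment $[-\varrho,\varrho]$, with $\gamma(0)=x$ and $|\gamma-\gamma'|\le e^{-cRm}$.
\end{itemize}
\end{Lem}

\begin{proof}
Apply Proposition \ref{key} with $\chi=-\delta/R$, $T=\delta m$ and $C_1\vep\le1$, so that $N=\lfloor Rm\rfloor$. Let $\mathcal A$ be generated by $x_m$, by $\D_T$, and by the $Q_{-N}^0$-names of both pasts. The two names are conditionally independent given $x_0$, so their informations about $x_0$ are subadditive. Thus $I(x_0;\mathcal A|x_m)\le C\delta m$, and $H(x_0|\mathcal A)\ge mF-C\delta m$.

Choose the two samples conditionally independently given $\mathcal A$. On the event $x\neq x'$, encode $x$ given $f^mx$ by means of the probabilities $1/J_m$. This gives
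\[
H(x_0|\mathcal A)\le\log2+\int_{\{x\ne x'\}}\log J_m(x)\le\log2+mF-\mathbb P(x=x')\,m\min\log J .
\]
Hence $\mathbb P(x=x')\le C\delta$, which proves (i).

With probability $1-\delta$, all four pasts lie in a fixed Pesin set and visit $\Lambda$ within bounded time after $-N$. By (P4), the backward orbit of a short unstable arc through $x'$ then stays in the charts of the corresponding past of $x$ for $N-O(1)$ steps. The graph transform gives (ii), with $c=|\lambda_1|/2$.
\end{proof}

By (i), $d(x,x')\ge C^{-1}L^{-m}$. Lifting $x,x'$ to nearby points of $\R^2$, we have $x'=gx$, where
\begin{equation}\label{deck}
g(z)=\tilde f^{-m}(\tilde f^mz+v),\qquad v\in\Z^2,\qquad 0<|v|\le L^m .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm2}]
\emph{Step 1: unstable manifolds do not depend on the past.} They are analytic curves \cite{Ru79}. Suppose that, with positive probability, two independent pasts of $x$ give different germs at $x$. Then there are $n$ and $p_0>0$ such that, with probability $p_0$, every point close to $x$ and within distance $\Delta$ of both curves lies within $C\Delta^{1/n}$ of $x$. Choose $\delta$ small in terms of $p_0$, and choose $R$ with $cR>n\log L$. Lemma \ref{lem:pairs} then contradicts $d(x,x')\ge C^{-1}L^{-m}$. So the germ is independent of the past.

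Almost every global unstable manifold has infinite length in both directions. Otherwise we could choose measurably one point in each global unstable manifold in $\hat M$, so that these manifolds would form an invariant measurable partition. The conditionally independent coupling over this partition is invariant, and is carried by backward asymptotic pairs. By recurrence it is diagonal. The unstable conditional measures are then atomic and $h_\mu(f)=0$, which is false.

By analytic continuation, the lifted unstable manifold through a typical $x\in\R^2$ is a curve $\Gamma(x)$ that does not depend on the past. By Definition \ref{def:J}(i), the maps $\tilde f^{\pm1}$ preserve the null sets of the lift of $\mu$. So on a set of full measure that is invariant under $\tilde f^{\pm1}$ and $\Z^2$, we have $\tilde f\Gamma(x)=\Gamma(\tilde fx)$ and $\Gamma(x+v)=\Gamma(x)+v$. In particular,
\[
g\,\Gamma(x)=\Gamma(gx)\qquad\text{for every $g$ of the form \eqref{deck}.}
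\]
Since $|\det A|\ge2$ and $\pm1$ is not an eigenvalue, either $A$ has an irrational real eigenvalue $\beta$ with $|\beta|<1$, or $A$ is expanding. In each case we use the semiconjugacy of Franks \cite{Fr}. Fix a small $\delta$, and let $R$ be large.

\emph{Step 2: the case $|\beta|<1$.} Take a linear form $\ell\ne0$ with $\ell A=\beta\ell$. The limit $\phi=\lim\beta^n\ell\circ\tilde f^{-n}$ is uniform, $\phi-\ell$ is bounded, and $\phi\circ\tilde f=\beta\phi$. It follows that $\phi$ is uniformly H\"older at small distances, with some exponent $\theta$.

Every compact arc of $\Gamma(x)$ is a translate of the image of a short arc under some $\tilde f^n$. Since $\ell\circ\tilde f=\beta\ell+O(1)$, the oscillation of $\ell$, and hence of $\phi$, is uniformly bounded on the curves $\Gamma(x)$. Applying this to $\Gamma(\tilde f^{-n}x)$ shows that $\phi$ is constant on $\Gamma(x)$.

By Lemma \ref{lem:pairs}, $gx$ is within $e^{-cRm}$ of $\Gamma(x)$. Every power $g^k$ is $L^{2m}$-Lipschitz, and $\phi$ is constant on $g^k\Gamma(x)$. Hence
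\[
|\phi(g^{k+1}x)-\phi(g^kx)|\le C\big(L^{2m}e^{-cRm}\big)^\theta\qquad\text{for all }k .
\]
But $\phi(g^kx)=\beta^{-m}\big(k\,\ell(v)+O(1)\big)$. Letting $k\to\infty$ gives $|\ell(v)|\le C(L^{2m}e^{-cRm})^\theta$. The slope of $\ell$ is a quadratic irrational, so $|\ell(v)|\ge C^{-1}|v|^{-1}\ge C^{-1}L^{-m}$. This is a contradiction for large $R$.

\emph{Step 3: the expanding case.} The map $\mathfrak h=\lim A^{-n}\tilde f^n$ is H\"older with some exponent $\theta$, commutes with integer translations, and satisfies $\mathfrak h\tilde f=A\mathfrak h$. It is constant on local stable manifolds. Moreover $\mathfrak h\circ g=\mathfrak h+u$, where $u=A^{-m}v$ and $|u|\ge\|A\|^{-m}$.

Extend $\gamma$ and $\gamma'$ to parametrizations of $\Gamma(x)$ and $\Gamma(x')$ by $\R$. Then $g\circ\gamma=\gamma'\circ\sigma$ for a homeomorphism $\sigma$ of $\R$, and $\sigma(0)\to0$ as $m\to\infty$. Put $\Delta=e^{-\theta cRm}$. For large $R$ we have $\Delta/|u|\to0$. Whenever $|\sigma(t)|\le\varrho$,
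\begin{equation}\label{shift}
\mathfrak h\gamma(\sigma(t))=\mathfrak h\gamma(t)+u+O(\Delta).
\end{equation}
So $\sigma$ has no fixed point in $[-\varrho,\varrho]$. It is increasing, since otherwise it would have a fixed point between $0$ and $\sigma(0)$. Each $t\in[-\varrho,\varrho]$ is therefore joined to the interval between $0$ and $\sigma(0)$ by a piece of $\sigma$-orbit inside $[-\varrho,\varrho]$. By \eqref{shift}, this piece has $O(1/|u|)$ steps, and the accumulated error is $O(\Delta/|u|)$. Thus $\mathfrak h\gamma([-\varrho,\varrho])$ lies within $o(1)$ of the line $\mathfrak h(x)+\R u$.

This holds with probability at least $1/2$ for every large $m$, and $\gamma$ does not depend on $m$. Hence $\mathfrak h(\gamma)$ lies in a line for a set of $\hat x$ of positive measure. Take such a point in the support of the restriction of $\hat\mu$ to a compact Pesin set. The local stable manifolds of nearby points of that set cross $\gamma$. So the $A$-invariant measure $\nu=\mathfrak h_*\mu$ on $\T^2$ gives positive mass to the projection $Z$ of a line.

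The deck transformations of $f^k$ preserve the null sets of $\mu$. Hence the translations by $A^{-k}\Z^2$ preserve the null sets of $\nu$. It follows that $\nu$ has no atoms: all preimages of an atom would be atoms, hence periodic, while $A$ is injective on periodic points. Distinct projected lines meet in a countable set, so recurrence gives $A^kZ=Z$ for some $k\ge1$. Then $A^{-k}Z\setminus Z$ is null.

For $w\in A^{-k}\Z^2$, the set $Z+w\subset A^{-k}Z$ has positive mass, so it equals $Z$. Therefore $A^{-k}\Z^2\subset\R e+\Z^2$, where $e$ is the direction of $Z$. This forces $e$ to be rational, and $A^k$ to act on $\R^2/\R e$ by $\pm1$. That is impossible for an expanding matrix.
\end{proof}

\subsection{Equidistribution of preimages}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $\mu$ be an ergodic $J$-measure. In case (a), the linear part is hyperbolic and $f$ is transitive \cite{AH}, so $\mu$ is inverse SRB by Theorem \ref{thm2}. In case (b), an invariant subbundle that does not contain $E_1$ lies in the unstable hyperplane of almost every past. Every cylinder of pasts has positive probability, and the hyperplanes vary continuously. So the subbundle lies in all of them, and it is trivial. Thus $\mu$ is irreducible, and Theorem \ref{thm1} applies.

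In both cases put $\psi=\log|Df|_{E_1}|-\log J$, which is a H\"older function. By \eqref{fold}, $h_\mu(f)+\int\psi\,d\mu=0$. For any invariant measure $\mu'$, concavity of the logarithm gives $F_{\mu'}(f)\le\int\log J\,d\mu'$. The inequality of \cite{Liu03,LW1} then gives $h_{\mu'}(f)+\int\psi\,d\mu'\le0$. So $\mu$ is an equilibrium state for $\psi$. This state is unique, by Bowen's theorem on the inverse limit \cite{Bo,QXZ}.

In case (c), compactness bounds the left side of \eqref{acs} below by some $c>0$. Iterating along the Markov chain, we see that any measurable unit vector field has mean backward logarithmic growth at least $kc$ in $kn$ steps. Hence $\lambda_1<0<\lambda_2$, and every invariant line field has negative exponent. So $\mu$ is irreducible. By Theorem \ref{thm1},
\[
h_\mu(f)=\int\log|\det Df|\,d\mu-\lambda_1=\lambda_2 .
\]
This is Pesin's formula, so $\mu$ is an SRB measure \cite{QZ}. Being ergodic and hyperbolic, it has a basin of positive area, by absolute continuity of the stable lamination. Since area is ergodic, $\mu$ is the area.

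In all cases the $J$-measure is therefore unique. For any sequence of starting points $x$, every limit of the averages in the statement is stationary for the chain, so it is equal to $\mu$. This gives uniform convergence.
\end{proof}

\subsection{An exceptional measure}\label{ex}
Let $A$ be an integer matrix with $d=|\det A|\ge2$. Take a small chart of $\T^2$ containing $[0,1]\times[-2,2]$, and put $X=[0,1]\times[-1,1]$. Define
\[
\psi_j(x,y)=\Big(\frac{2j-2+x}{2d},\ \pm2y\Big),\qquad 1\le j\le d,
\]
where the sign is that of $\det A$. The discs $\psi_j(X)$ are disjoint. So are the images of $X$ under the $d$ inverse branches $A_j^{-1}$ of $A$. By the disc theorem, there is a $C^\infty$ diffeomorphism $g$ isotopic to the identity such that $g\circ\psi_j=A_j^{-1}$ on $X$.

The maps $\psi_j$ are then all the inverse branches over $X$ of the covering $f=A\circ g$. The uniform self-similar measure $\mu$ of the maps $\psi_j$ on the axis $y=0$ is a $J$-measure for $J\equiv d$. Its exponents are $-\log2$ and $\log2d$, and $h_\mu(f)=F_\mu(f)=\log d$. Thus \eqref{fold} fails, and $\mu$ is not inverse SRB. In agreement with Theorem \ref{thm1}, the horizontal direction is an invariant line field.

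\begin{thebibliography}{99}
\bibitem{An} M. Andersson, Transitivity of conservative toral endomorphisms, arXiv:1501.01670.
\bibitem{ACS} M. Andersson, P. D. Carrasco and R. Saghin, Non-uniformly hyperbolic endomorphisms, arXiv:2206.08295.
\bibitem{AH} N. Aoki and K. Hiraide, \emph{Topological Theory of Dynamical Systems}, North-Holland, 1994.
\bibitem{BP} L. Barreira and Ya. Pesin, \emph{Nonuniform Hyperbolicity}, Cambridge Univ. Press, 2007.
\bibitem{BQ} Y. Benoist and J.-F. Quint, Mesures stationnaires et ferm\'es invariants des espaces homog\`enes, \emph{Ann. of Math.} 174 (2011).
\bibitem{Bo} R. Bowen, Some systems with unique equilibrium states, \emph{Math. Systems Theory} 8 (1974).
\bibitem{BEFR} A. Brown, A. Eskin, S. Filip and F. Rodriguez Hertz, Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method, preprint, 2025.
\bibitem{BR} A. Brown and F. Rodriguez Hertz, Measure rigidity for random dynamics on surfaces and related skew products, \emph{J. Amer. Math. Soc.} 30 (2017).
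\bibitem{EM} A. Eskin and M. Mirzakhani, Invariant and stationary measures for the $SL(2,\R)$ action on moduli space, \emph{Publ. Math. IH\'ES} 127 (2018).
\bibitem{Fr} J. Franks, Anosov diffeomorphisms, \emph{Proc. Sympos. Pure Math.} 14 (1970).
\bibitem{HS} M. Hochman and P. Shmerkin, Local entropy averages and projections of fractal measures, \emph{Ann. of Math.} 175 (2012).
\bibitem{KK} B. Kalinin and A. Katok, Measure rigidity beyond uniform hyperbolicity: invariant measures for Cartan actions on tori, \emph{J. Mod. Dyn.} 1 (2007).
\bibitem{KS} B. Kalinin and V. Sadovskaya, Normal forms for non-uniform contractions, \emph{J. Mod. Dyn.} 11 (2017).
\bibitem{KSp} A. Katok and R. Spatzier, Invariant measures for higher-rank hyperbolic abelian actions, \emph{Ergodic Theory Dynam. Systems} 16 (1996).
\bibitem{LS} F. Ledrappier and J.-M. Strelcyn, A proof of the estimation from below in Pesin's entropy formula, \emph{Ergodic Theory Dynam. Systems} 2 (1982).
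\bibitem{LY} F. Ledrappier and L.-S. Young, The metric entropy of diffeomorphisms I, II, \emph{Ann. of Math.} 122 (1985).
\bibitem{LW1} G. Liao and S. Wang, Ruelle inequality of folding type for $C^{1+\alpha}$ maps, \emph{Math. Z.} 290 (2018).
\bibitem{LW} G. Liao and S. Wang, Entropy formula of folding type for $C^{1+\alpha}$ maps, \emph{Comm. Math. Phys.}, to appear; arXiv:2411.18344.
\bibitem{LOP} Y. Lima, D. Obata and M. Poletti, Measures of maximal entropy for non-uniformly hyperbolic maps, preprint, 2024.
\bibitem{Liu03} P.-D. Liu, Ruelle inequality relating entropy, folding entropy and negative Lyapunov exponents, \emph{Comm. Math. Phys.} 240 (2003).
\bibitem{Liu08} P.-D. Liu, Invariant measures satisfying an equality relating entropy, folding entropy and negative Lyapunov exponents, \emph{Comm. Math. Phys.} 284 (2008).
\bibitem{Ma} R. Ma\~n\'e, A proof of Pesin's formula, \emph{Ergodic Theory Dynam. Systems} 1 (1981).
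\bibitem{Mi} E. Mihailescu, Physical measures for multivalued inverse iterates near hyperbolic repellors, \emph{J. Stat. Phys.} 139 (2010).
\bibitem{MR} M. Misiurewicz and A. Rodrigues, Counting preimages, \emph{Ergodic Theory Dynam. Systems} 38 (2018).
\bibitem{QXZ} M. Qian, J.-S. Xie and S. Zhu, \emph{Smooth Ergodic Theory for Endomorphisms}, Lecture Notes in Math. 1978, Springer, 2009.
\bibitem{QZ} M. Qian and S. Zhu, SRB measures and Pesin's entropy formula for endomorphisms, \emph{Trans. Amer. Math. Soc.} 354 (2002).
\bibitem{Ru79} D. Ruelle, Ergodic theory of differentiable dynamical systems, \emph{Publ. Math. IH\'ES} 50 (1979).
\bibitem{Ru96} D. Ruelle, Positivity of entropy production in nonequilibrium statistical mechanics, \emph{J. Stat. Phys.} 85 (1996).
\end{thebibliography}

\end{document}
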